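\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\title{Dyadic variations of the Liouville quantum gravity metric\\ and their applications at criticality}
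\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We analyse the covering numbers of the $\gamma$-Liouville quantum gravity (LQG) metric, for every $\gamma\in(0,2]$, by tracking their variations along dyadic partitions. A law of large numbers for the increments of these variations, together with Wong's limit theorem for power variations of critical chaos, gives:
(i) the existence of the Minkowski content under a pure power normalisation, and its identification with the LQG measure, up to and including $\gamma=2$;
(ii) the recovery of the critical measure from the critical metric; and
(iii) the exact order of the modulus of continuity of the critical metric, whose exponent was left undetermined by Ding and Gwynne.
\end{abstract}

\section{Introduction}

\subsection{Setup and main results}
Liouville quantum gravity with parameter $\gamma\in(0,2]$ attaches two objects to a planar Gaussian free field (GFF) $h$. The area measure $\mu_h$ is a Gaussian multiplicative chaos, formally $e^{\gamma h}\dd x$ \cite{DS11,DRSVa,DRSVb}. The metric $D_h$ is obtained by formally weighting Euclidean lengths by $e^{\xi h}$ for a certain $\xi=\xi(\gamma)>0$. It was constructed in \cite{DDDF,GM} for $\gamma<2$ and in \cite{DGu} for the critical value $\gamma=2$. We write
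\[
Q:=\frac2\gamma+\frac\gamma2,\qquad d_\gamma:=\frac{\gamma}{\xi}.
\]
For $\gamma<2$, the number $d_\gamma$ is the Hausdorff dimension of $(\C,D_h)$ \cite{GP}.

The two constructions are quite different, and this article is about the relation between their outputs. A \emph{GFF plus a continuous function} will mean the sum of a whole-plane GFF and a possibly random continuous function. For a bounded set $A\subset\C$, let $N_\eps(A)$ be the least number of open $D_h$-balls of radius $\eps$ needed to cover $A$. Our first result identifies the Minkowski content of the metric.

\begin{theo}\label{thm:content}
Let $\gamma\in(0,2]$. There is a deterministic constant $\mathfrak c_\gamma\in(0,\infty)$ with the following property. If $h$ is a GFF plus a continuous function and $A$ is a compact set with $\mu_h(\partial A)=0$ almost surely, then
\[
\eps^{d_\gamma}N_\eps(A)\xrightarrow[\eps\to0]{}\mathfrak c_\gamma\,\mu_h(A)\qquad\text{in probability.}
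\]
More precisely, every sequence tending to $0$ has a deterministic subsequence $(\eps_k)$, not depending on $h$, such that almost surely, for all bounded sets $A$ at once,
\begin{equation}\label{eq:pathwise}
\mathfrak c_\gamma\,\mu_h(A^\circ)\le\liminf_{k\to\infty}\eps_k^{d_\gamma}N_{\eps_k}(A)\le\limsup_{k\to\infty}\eps_k^{d_\gamma}N_{\eps_k}(A)\le\mathfrak c_\gamma\,\mu_h(\overline A).
\end{equation}
\end{theo}

No logarithmic correction appears at $\gamma=2$, although one is needed to construct $\mu_h$. Our second result concerns the regularity of the critical metric. For a non-empty bounded open set $U$, put
\[
\omega(\delta):=\sup\{D_h(z,w):z,w\in U,\ |z-w|\le\delta\},\qquad
\widetilde\omega(\delta):=(\log\delta^{-1})^{\xi/4}\,\omega(\delta).
\]

\begin{theo}\label{thm:modulus}
Let $\gamma=2$ and let $h$ be a GFF plus a continuous function.
\begin{itemize}
\item[(i)] Both $\widetilde\omega(\delta)$ and $1/\widetilde\omega(\delta)$ are tight as $\delta\to0$.
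\item[(ii)] Almost surely, for every $\eta>0$,
\[
\limsup_{\delta\to0}\widetilde\omega(\delta)=\infty
\qquad\text{and}\qquad
\lim_{\delta\to0}\frac{\widetilde\omega(\delta)}{(\log\log\delta^{-1})^{\xi/2+\eta}}=0.
\]
\end{itemize}
\end{theo}

\begin{rem}
We do not identify $\mathfrak c_\gamma$. We also do not prove almost sure convergence along all $\eps\to0$ in Theorem \ref{thm:content}, or convergence in law of $\widetilde\omega(\delta)$.
\end{rem}

\subsection{Motivation and applications}

\subsubsection{Recovering the measure from the metric}
A basic question about a random metric measure space is whether its measure can be read off from its metric. Le Gall \cite{LG} answered it for the Brownian sphere, which corresponds to $\gamma=\sqrt{8/3}$, by showing that the volume is a Hausdorff measure. For general $\gamma<2$, Ang, Falconet and Sun \cite{AFS} proved that $N_\eps=\eps^{-d_\gamma+o(1)}$.

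The closest earlier result to Theorem \ref{thm:content} is due to Gwynne and Sung \cite{GS}. For $\gamma<2$, they proved that $N_\eps(A)/\mathfrak b_\eps\to\mu_h(A)$ in probability, where $\mathfrak b_\eps$ is a deterministic regularly varying function comparable to $\eps^{-d_\gamma}$. Their work leaves open whether $\eps^{d_\gamma}\mathfrak b_\eps$ converges, that is, whether the Minkowski content exists in the classical sense. It also does not cover $\gamma=2$, as the proof uses the subcritical mating of trees. To our knowledge, the critical case was open under any normalisation.

Theorem \ref{thm:content} settles both points. By \eqref{eq:pathwise} and inner regularity, it also has the following consequence, which is new for $\gamma=2$.

\begin{cor}\label{cor:recover}
Let $\gamma\in(0,2]$. Almost surely, for every open set $O$,
\[
\mu_h(O)=\mathfrak c_\gamma^{-1}\sup_{K\subset O\text{ compact}}\ \limsup_{k\to\infty}\ \eps_k^{d_\gamma}N_{\eps_k}(K).
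\]
In particular, $\mu_h$ is determined by $(\C,D_h)$ viewed as an abstract metric space.
\end{cor}

\subsubsection{Regularity of the critical metric}
For $\gamma<2$ the metric $D_h$ is locally H\"older continuous with respect to the Euclidean metric \cite{DFGPS}. This fails at $\gamma=2$. Ding and Gwynne \cite{DGt} showed that the critical metric is nevertheless continuous. More precisely, for each $\theta<\xi/4$ there is a random finite $C$ such that
\begin{equation}\label{eq:DG}
D_h(z,w)\le C\left(\log\left(2+|z-w|^{-1}\right)\right)^{-\theta}\qquad\forall z,w\in U.
\end{equation}
They also showed that \eqref{eq:DG} fails for $\theta>3\xi/4$, and left the optimal exponent undetermined. Theorem \ref{thm:modulus}(ii) closes this gap and decides the endpoint.

\begin{cor}\label{cor:exponent}
Let $\gamma=2$. The estimate \eqref{eq:DG} holds almost surely if $\theta<\xi/4$, and fails almost surely if $\theta\ge\xi/4$.
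\end{cor}

The two earlier exponents have counterparts for branching random walks. There the minimal position at time $n$ is typically $\frac32\log n$, but drops to $\frac12\log n$ at exceptional times \cite{HS}. The quantity $\omega(\delta)$ sees every scale below $\delta$, so the exceptional times decide its size.

\subsubsection{Discussion}
Our starting point is Wong's work \cite{Won26} on the power variations $\sum_S M(S)^p$ of a critical chaos $M$, where $S$ runs over the cells of a fine partition. We take two ideas from it. The first is to study such sums by conditioning on the coarse part of the field, which leaves cells with finite-range dependence and an intensity given by an approximation of the chaos. The second is that a non-degenerate power variation forces some cells to be unusually large. In \cite{Won26} this yields the optimal modulus of continuity of the critical \emph{measure}. The metric is not considered there.

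The property of $S\mapsto M(S)^p$ that we carry over is superadditivity. If $\Theta$ is a superadditive function of dyadic squares whose variations tend to zero, then
\begin{equation}\label{eq:telescope}
\sum_{S\text{ of generation }n}\Theta(S)=\sum_{T\text{ of generation}\ \ge n}\Big[\Theta(T)-\sum_{T'\text{ child of }T}\Theta(T')\Big],
\end{equation}
and every bracket is non-negative. Covering numbers become superadditive and local once a metric neighbourhood of the boundary of each square is removed. We prove a law of large numbers for sums of local terms under a plain $L^1$ condition. Since the terms are non-negative, that condition follows from tightness of $\eps^{d_\gamma}N_\eps$, and no estimate of boundary effects is needed. Applying \eqref{eq:telescope} to $\mu_h(S)^p$ instead lets us pass from large masses to large distances.

Sums of this type are modelled on branching processes counted with a random characteristic \cite{Ner}, which Gatzouras \cite{Gat} used for the Minkowski content of random self-similar sets. Our a priori bounds use the chaining construction of \cite{DFGPS}. They also limit the time that a nested sequence of squares spends near a given height, in the spirit of \cite{DGt,AHS}.

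\subsection{Organisation}
\begin{itemize}
\item Section \ref{sec:prelim} states the results we quote on the field, the measure and the metric, and proves a many-to-one formula for dyadic squares.
\item Section \ref{sec:lln} proves the law of large numbers for sums of local terms.
\item Section \ref{sec:content} gives a priori bounds on covering numbers and diameters, and then proves Theorem \ref{thm:content}.
\item Section \ref{sec:modulus} proves Theorem \ref{thm:modulus} by means of power variations.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
Let $S_0:=[0,1]^2$. Let $\cD_n$ be the set of closed dyadic squares of side $2^{-n}$ in $S_0$, and let $\cD:=\bigcup_{n\ge0}\cD_n$. A \emph{chain} is a sequence of such squares, each a child of the previous one. We write
\[
t_n:=n\log2,\qquad \nu:=Q-\gamma,
\]
so that $\nu\ge0$, with equality exactly when $\gamma=2$. Note that $\gamma Q=2+\gamma^2/2$. Constants $c,C\in(0,\infty)$ may change from line to line.

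\subsection{The field and its scale decomposition}
Fix a smooth, radial, non-negative, positive definite function $\rho$ on $\R^2$, supported in $B(0,1/2)$ and with $\rho(0)=1$. Let $X$ be the associated $\star$-scale invariant field, with martingale decomposition $(X_t)_{t\ge0}$:
\[
\E[X_s(x)X_t(y)]=\int_0^{\min(s,t)}\rho(e^u(x-y))\,\dd u.
\]
The fine field $X^{(t)}:=X-X_t$ is independent of $(X_u)_{u\le t}$ and has the law of $X(e^t\,\cdot)$. Its restrictions to sets at distance at least $e^{-t}$ are independent.

\begin{lem}\label{lem:field}
There is a smooth centred Gaussian field $g$, independent of $X$, such that $h:=g+X$ is a whole-plane GFF plus a random constant. Moreover, on $B(0,9)$ the field $g$ has constant variance and $h$ has covariance $\kappa-\log|x-y|$ for a constant $\kappa$.
\end{lem}

\begin{proof}
Put $K(x):=\int_0^\infty\rho(e^ux)\,\dd u$ and $G(x):=\int_{-\infty}^0(\rho(e^ux)-1)\,\dd u$. The function $G$ is smooth with $G(x)=O(|x|^2)$, and a change of variable gives
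\begin{equation}\label{eq:KG}
K(x)+G(x)=c_\rho-\log|x|
\end{equation}
for a constant $c_\rho$. Continuing the decomposition of $X$ to negative times produces a smooth field $g$, defined modulo constants, with $\E|g(x)-g(y)|^2=-2G(x-y)$. By \eqref{eq:KG}, $g+X$ is a whole-plane GFF modulo constants.

Normalise $g$ to have average zero on $\partial B(0,10)$. Since $K$ is supported in $B(0,1/2)$, \eqref{eq:KG} shows that the average of $G(x-\cdot)$ over this circle does not depend on $x\in B(0,9)$. Hence $\E[g(x)g(y)]-G(x-y)$ is constant on $B(0,9)$.
\end{proof}

From now on $h$ denotes this reference field, unless stated otherwise. We set
\[
Y_t:=g+X_t,\qquad \cF_t:=\sigma(g,\,X_u:u\le t),\qquad V_k(x):=Qt_k-Y_{t_k}(x).
\]
The covariance formula gives
\begin{equation}\label{eq:smooth}
\E|Y_t(x)-Y_t(y)|^2\le Ce^{2t}|x-y|^2.
\end{equation}
By \cite{DRSVa}, $\sup_{t\ge0,\,x\in S_0}(X_t(x)-2t)$ is almost surely finite. Since $Q\ge2$, it follows that
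\begin{equation}\label{eq:barrierX}
\inf_{k\ge0,\,x\in S_0}V_k(x)>-\infty\qquad\text{almost surely.}
\end{equation}

\subsection{The measure and its power variations}
Define
\[
m_k(\dd x):=e^{\gamma Y_{t_k}(x)-\gamma^2t_k/2}\,\dd x=4^ke^{-\gamma V_k(x)}\,\dd x.
\]
We use the following standard facts \cite{DS11,Ber,DRSVa,DRSVb,Pow}. The usual definitions of $\mu_h$ agree up to a deterministic factor, which only affects the value of $\mathfrak c_\gamma$. We fix this factor so that, for each $S\in\cD$ and in probability,
\begin{equation}\label{eq:gmc}
m_k(S)\to\mu_h(S)\quad\text{if }\gamma<2,\qquad\qquad\int_SV_k\,\dd m_k\to\mu_h(S)\quad\text{if }\gamma=2.
\end{equation}
For $\gamma=2$ the sequence $\sqrt k\,m_k(S)$ is tight. Almost surely, $\mu_h$ has no atoms, is positive on non-empty open sets and does not charge any given line. It is locally determined by the field, and for continuous $f$ and fixed $r>0$, $z\in\C$,
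\begin{equation}\label{eq:mucov}
\mu_{h+f}=e^{\gamma f}\mu_h,\qquad \mu_h(z+rA)=\mu_{h(z+r\cdot)+Q\log r}(A).
\end{equation}

For $\gamma=2$, let $M$ be the critical chaos of $X$, so that $\mu_h=c\,e^{2g}M$ on $S_0$. We need two results of Wong.

\begin{theo}[{\cite[Theorem 1.3]{Won26}}]\label{thm:wong}
Let $p>1$. Then $n^{p/2}\sum_{S\in\cD_n}M(S)^p$ converges in law, stably with respect to $\sigma(X_t:t\ge0)$, to $c_p\sum_iz_i$. Here $c_p>0$ is a constant and, conditionally on this $\sigma$-algebra, $(z_i)$ is a Poisson process on $(0,\infty)$ with intensity $M(S_0)z^{-1-1/p}\dd z$.
\end{theo}

\begin{lem}[{\cite[Lemma 3.2]{Won19}}]\label{lem:mixed}
If $B_1,B_2$ are disjoint bounded sets separated by a line and $q\in[\frac12,\frac12+\frac1{2\sqrt2})$, then $\E[(M(B_1)M(B_2))^q]<\infty$.
\end{lem}

\subsection{The metric}
Write $D_h(\cdot,\cdot\,;O)$ for the internal metric of an open set $O$. For every $\gamma\in(0,2]$, and for $h$ any GFF plus a continuous function, the following hold almost surely \cite{GM,DGu,DGt}.
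\begin{itemize}
\item[(M1)] $D_h$ is a length metric which induces the Euclidean topology.
\item[(M2)] For each fixed open set $O$, the metric $D_h(\cdot,\cdot\,;O)$ is determined by $h|_O$.
\item[(M3)] For every continuous $f$, the metric $D_{h+f}$ is obtained by weighting $D_h$-lengths by $e^{\xi f}$.
\item[(M4)] For fixed $r>0$ and $z\in\C$, we have $D_h(z+ru,z+rv)=D_{h(z+r\cdot)+Q\log r}(u,v)$ for all $u,v$.
\end{itemize}
Let $\sh$ be a whole-plane GFF with average zero on the unit circle $\partial\D$. The only quantitative input we need is the following, from \cite[Proposition 3.1]{DFGPS} and \cite[Proposition 1.8]{Pfe}.
\begin{itemize}
\item[(M5)] If $O$ is open and connected, and $K_1,K_2\subset O$ are disjoint connected compact sets which are not singletons, then $D_\sh(K_1,K_2;O)$ has finite moments of all positive orders.
\end{itemize}

For $T\in\cD_n$ with centre $x_T$, let $B_T:=B(x_T,2^{-n})$, and let $\theta_T$ be the uniform probability measure on $\partial B_T$. Then $T\subset B_T$, and $\overline{B_{T'}}\subset B_T$ for each child $T'$ of $T$. Define the \emph{height} and the \emph{local field} of $T$ by
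\[
V(T):=Qt_n-h(\theta_T),\qquad \sh_T:=\big(h(x_T+2^{-n}\,\cdot)-h(\theta_T)\big)\big|_\D.
\]
Each $\sh_T$ has the law of $\sh|_\D$. By (M2)--(M4) and \eqref{eq:mucov}, after mapping $B_T$ onto $\D$,
\begin{equation}\label{eq:local}
D_h(\cdot,\cdot\,;B_T)=e^{-\xi V(T)}D_{\sh_T}(\cdot,\cdot\,;\D),\qquad \mu_h|_{B_T}=e^{-\gamma V(T)}\mu_{\sh_T}.
\end{equation}

\subsection{Random walk estimates}
Under $\bP_v$, let $(Z_k)_{k\ge0}$ be a random walk started at $v$, with Gaussian steps of mean $\nu\log2$ and variance $\log2$, and independent of $\sh$. We write $\bP$ when $Z_0$ has a fixed non-degenerate Gaussian law. Put $\tau_b:=\min\{k\ge0:Z_k\le b\}$.

\begin{lem}\label{lem:walk}
For $v>b$ and measurable $f\ge0$,
\begin{equation}\label{eq:green}
\bE_v\Big[\sum_{1\le k<\tau_b}f(Z_k)\Big]\le C\int_b^\infty\big(1+\min(v,w)-b\big)f(w)\,\dd w.
\end{equation}
For $a\ge0$ and $n\ge1$,
\begin{align}
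\bE\Big[\sum_{0\le k<\tau_{-a}}f(Z_k)\Big]&\le C(1+a)\|f\|_{L^1(\R)},\label{eq:green2}\\
\bP(\tau_{-a}>n)&\le C(1+a)n^{-1/2}\qquad\text{if }\nu=0.\label{eq:ballot}
\end{align}
\end{lem}

\begin{proof}
If $\nu>0$, the walk has a bounded Green density and \eqref{eq:green} is immediate. Let $\nu=0$ and $w\ge b$. We use the gambler's ruin estimates of \cite[Section 5.1]{LL}, where the bound behind \eqref{eq:ballot} can also be found. From $v$, the walk reaches $[w,\infty)$ before $\tau_b$ with probability at most $C(1+v-b)/(1+w-b)$. From any point of $[w,w+1]$, it goes below $b$ before returning to this interval with probability at least $c/(1+w-b)$. So the expected number of visits to $[w,w+1]$ before $\tau_b$ is at most $C(1+\min(v,w)-b)$. One further Gaussian step turns this into \eqref{eq:green}. Integrating over $Z_0$, which has a bounded density, gives \eqref{eq:green2}.
\end{proof}

The heights of different squares do not form a branching random walk. Along a single chain, however, they form an exact random walk, and this suffices for first moments.

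\begin{lem}[Many-to-one formula]\label{lem:mto}
Let $S\in\cD_n$ and $k\ge0$. For $T\in\cD_{n+k}$ inside $S$, let $S=T_0\supset\dots\supset T_k=T$ be the chain leading to $T$. For measurable $F\ge0$,
\[
\E\Big[\sum_TF\big(V(T_0),\dots,V(T_k),\sh_T\big)\,\Big|\,V(A),\,A\supseteq S\Big]
=\bE_{V(S)}\Big[e^{\gamma(Z_k-Z_0)}F(Z_0,\dots,Z_k,\sh|_\D)\Big].
\]
For $S=S_0$, the unconditional expectation equals $c\,\bE[e^{\gamma Z_k}F(Z_0,\dots,Z_k,\sh|_\D)]$.
\end{lem}

\begin{proof}
For $A\in\cD_i$, the logarithmic potential of $\theta_A$ equals $t_i$ on $\overline{B_A}$. Hence $\operatorname{Cov}(h(\theta_A),h(\lambda))=(\kappa+t_i)\lambda(\C)$ for every finite-energy signed measure $\lambda$ on $\overline{B_A}$. Since the discs along a chain are nested, the circle averages along the chain from $S_0$ to $T$ have independent increments of variance $\log2$, and all of them are independent of $\sh_T$.

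An increment $\Delta$ of $V$ is therefore Gaussian with mean $Q\log2$ and variance $\log2$. We have $4\E[e^{-\gamma\Delta}]=1$, and under the weight $4e^{-\gamma\Delta}$ the mean of $\Delta$ becomes $\nu\log2$. Summing over the $4^k$ squares gives the first claim. For the second, tilt the law of $V(S_0)$ by $e^{-\gamma V(S_0)}$.
\end{proof}

Define the barrier event $\cA_a:=\{V(T)>-a\text{ for all }T\in\cD\}$. Counting the first squares along each chain at which the barrier fails gives
\begin{equation}\label{eq:barrier}
\PP(\cA_a^c)\le c\,\bE\big[e^{\gamma Z_{\tau_{-a}}};\,\tau_{-a}<\infty\big]\le Ce^{-\gamma a}.
\end{equation}

The same tilt applies at a fixed point $x\in S_0$, with a Gaussian initial law not depending on $x$:
\begin{equation}\label{eq:mtopoint}
\E\big[4^ke^{-\gamma V_k(x)}F(V_0(x),\dots,V_k(x))\big]=c\,\bE[F(Z_0,\dots,Z_k)].
\end{equation}
Together with \eqref{eq:green2} and \eqref{eq:barrierX}, this shows that for deterministic functions $f_L$,
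\begin{equation}\label{eq:L1small}
\|f_L\|_{L^1(\R)}\to0\quad\Longrightarrow\quad\sum_{k\ge0}\int_{S_0}|f_L(V_k)|\,\dd m_k\to0\ \text{ in probability.}
\end{equation}

\section{Analysis of dyadic variations}\label{sec:lln}
We now study sums like the right-hand side of \eqref{eq:telescope}. The parameter $L$ below will correspond to the metric scale $\eps=e^{-\xi L}$, for which $\eps^{d_\gamma}=e^{-\gamma L}$.

\begin{defi}
A characteristic is a measurable real function $\phi$ of a real number and a distribution on $\D$. We write
\[
\phi_L(T):=\phi(L-V(T),\sh_T),\quad
I(\phi):=\int_\R e^{-\gamma y}\,\E[\phi(y,\sh|_\D)]\,\dd y,\quad
\|\phi\|:=I(|\phi|).
\]
\end{defi}

\begin{theo}\label{thm:lln}
There is a constant $c_*\in(0,\infty)$ such that, for every characteristic with $\|\phi\|<\infty$ and every $S\in\cD$,
\[
e^{-\gamma L}\sum_{T\in\cD,\ T\subset S}\phi_L(T)\xrightarrow[L\to\infty]{}c_*I(\phi)\mu_h(S)\qquad\text{in probability.}
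\]
\end{theo}

\subsection{Reduction to smooth characteristics}
Lemma \ref{lem:mto} and \eqref{eq:green2} give, for every characteristic and every $L$,
\begin{equation}\label{eq:first}
\E\Big[\ind_{\cA_a}\sum_{T\in\cD}|\phi_L(T)|\Big]\le C(1+a)\int_\R e^{\gamma w}\,\E|\phi(L-w,\sh|_\D)|\,\dd w=C(1+a)e^{\gamma L}\|\phi\|.
\end{equation}

Let $\lambda_0$ be the uniform probability measure on $\partial\D$. Call $\phi$ \emph{smooth} if
\[
\phi(y,\sh)=F(y,\sh(f_1),\dots,\sh(f_r))
\]
with $F\in C_c^\infty(\R^{r+1})$ and linearly independent $f_1,\dots,f_r\in C_c^\infty(\D)$. In this case put $\lambda_i:=f_i-(\int f_i)\lambda_0$ for $i\ge1$, and let $\lambda_i^T$ be the image of $\lambda_i$ under the map $\D\to B_T$. For $T\in\cD_n$ we then have
\begin{equation}\label{eq:cylinder}
\phi_L(T)=F\big(L-Qt_n+h(\lambda_0^T),\,h(\lambda_1^T),\dots,h(\lambda_r^T)\big).
\end{equation}

Fix $S\in\cD_{k_0}$. For large $L$ set
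\[
j:=\lceil\sqrt L\,\rceil,\qquad s:=t_j,\qquad N:=\lceil L^3\rceil.
\]
Let $q_L$ be the Gaussian density with mean $L-\nu s$ and variance $s$, and define
\[
\Sigma_L:=\sum_{k=k_0}^{N-1}\int_Sq_L(V_k)\,\dd m_k.
\]
The proof of Theorem \ref{thm:lln} rests on two lemmas.

\begin{lem}\label{lem:freeze}
If $\phi$ is smooth, then $e^{-\gamma L}\sum_{T\subset S}\phi_L(T)-e^{\gamma^2c_\rho/2}I(\phi)\,\Sigma_L\to0$ in probability.
\end{lem}

\begin{lem}\label{lem:sum}
In probability, $\Sigma_L$ converges to $\mu_h(S)/(\nu\log2)$ if $\gamma<2$, and to $2\mu_h(S)/\log2$ if $\gamma=2$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:lln}, assuming Lemmas \ref{lem:freeze} and \ref{lem:sum}]
The lemmas give the result for smooth characteristics. These are dense for $\|\cdot\|$, because countably many variables $\sh(f)$ generate the $\sigma$-algebra of $\sh|_\D$. If $\|\phi-\phi'\|\le\delta$, then $|I(\phi)-I(\phi')|\le\delta$. Moreover, by \eqref{eq:barrier} and \eqref{eq:first},
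\[
\PP\Big(e^{-\gamma L}\sum_T|\phi_L(T)-\phi'_L(T)|>\sqrt\delta\Big)\le Ce^{-\gamma a}+C(1+a)\sqrt\delta
\]
uniformly in $L$. Let $\delta\to0$ and then $a\to\infty$.
\end{proof}

\subsection{Conditioning on the coarse field}
We condition each generation on the field $j$ generations earlier. With $j\asymp\sqrt L$, the approximation errors are smaller than any power of $L$, while the price $4^j$ of the dependence is much less than $e^{\gamma L}$. Crude bounds can therefore be summed over $N$ generations.

\begin{proof}[Proof of Lemma \ref{lem:freeze}]
Constants may depend on $\phi$ and $S$. Choose $K$ such that $F$ vanishes when its first argument is outside $[-K,K]$.

\emph{Step 1: discarding generations.} The squares of generation less than $k_0+j$ contribute $O(4^j)=o(e^{\gamma L})$. By Lemma \ref{lem:mto}, the expected absolute contribution of generations beyond $N$, on the event $\cA_a$, is at most
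\[
Ce^{\gamma L}\,\bE\big[\#\{k:N<k<\tau_{-a},\ |Z_k-L|\le K\}\big].
\]
If $\nu>0$, the last expectation tends to $0$ by the Gaussian tail bound. If $\nu=0$, the Markov property at time $N$, \eqref{eq:ballot} and \eqref{eq:green} bound it by $C(1+a)N^{-1/2}(1+a+L)$, which also tends to $0$. It remains to treat $T\in\cD_{k+j}$ with $k_0\le k<N$.

\emph{Step 2: freezing the coarse field.} For such $T$ and $x\in T$, let $\phi_L(T;x)$ be given by \eqref{eq:cylinder} with $h$ replaced by $Y_{t_k}(x)+X^{(t_k)}$. This changes the arguments of $F$ by a centred Gaussian vector $\mathbf e$, and $\E|\mathbf e|^2\le C4^{-j}$ by \eqref{eq:smooth}. With $y_T:=L-V(T)$,
\[
|\phi_L(T)-\phi_L(T;x)|\le C|\mathbf e|\,\ind_{\{y_T\ge-K-|\mathbf e|\}}\le C|\mathbf e|\,e^{\gamma|\mathbf e|}e^{\gamma y_T}.
\]
We have $\E[e^{\gamma y_T}]=Ce^{\gamma L}4^{-k-j}$ and $\operatorname{Var}(y_T)\le CL^3$. By Cauchy--Schwarz, tilting by $e^{\gamma y_T}$ shifts $\mathbf e$ by $O(L^{3/2}2^{-j})$. Hence
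\[
\E|\phi_L(T)-\phi_L(T;x)|\le CL^{3/2}2^{-j}e^{\gamma L}4^{-k-j}.
\]
Let $\bar\phi(T)$ be the average of $\phi_L(T;x)$ over $x\in T$. Replacing every $\phi_L(T)$ by $\bar\phi(T)$ costs $O(L^{9/2}2^{-j}e^{\gamma L})=o(e^{\gamma L})$ in $L^1$. We also obtain
\[
\E[\bar\phi(T)^2]\le C\,\E|\bar\phi(T)|\le Ce^{\gamma L}4^{-k-j}.
\]

\emph{Step 3: concentration.} Given $\cF_{t_k}$, the variable $\bar\phi(T)$ depends only on $X^{(t_k)}$ in $\overline{B_T}$. It is therefore conditionally independent of $\bar\phi(T')$ for all but $C4^j$ of the squares $T'\in\cD_{k+j}$. Summing over $T\in\cD_{k+j}$ inside $S$,
\[
\E\Big[\Big(\sum_T\big(\bar\phi(T)-\E[\bar\phi(T)\mid\cF_{t_k}]\big)\Big)^2\Big]\le C4^j\sum_T\E[\bar\phi(T)^2]\le C4^je^{\gamma L}.
\]
By the triangle inequality over $k$, passing to conditional means costs $O(L^32^je^{\gamma L/2})=o(e^{\gamma L})$ in $L^2$.

\emph{Step 4: the conditional mean.} For $0\le i\le r$, let $A_i$ be $X$ tested against the image of $\lambda_i$ under $z\mapsto2^{-j}z$, and put $\mathbf A:=(A_1,\dots,A_r)$. By stationarity and scaling of the fine field,
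\[
\E[\phi_L(T;x)\mid\cF_{t_k}]=\E\big[F(L-v-Qs+A_0,\mathbf A)\big]\Big|_{v=V_k(x)}.
\]
Write $\widetilde F(y,\cdot):=e^{-\gamma y}F(y,\cdot)$. Then
\[
e^{-\gamma L}\sum_T\E[\bar\phi(T)\mid\cF_{t_k}]=\int_Sf_L(V_k)\,\dd m_k,
\]
where
\[
f_L(v):=\E\big[4^je^{\gamma(A_0-Qs)}\,\widetilde F(L-v-Qs+A_0,\mathbf A)\big].
\]
By \eqref{eq:L1small}, it suffices to prove that
\begin{equation}\label{eq:fL}
\big\|f_L-e^{\gamma^2c_\rho/2}I(\phi)\,q_L\big\|_{L^1(\R)}\to0.
\end{equation}

The logarithmic potential of $\lambda_0$ vanishes on $\overline\D$, and the other $\lambda_i$ have total mass zero. So \eqref{eq:KG} gives $\operatorname{Var}A_0=s+c_\rho+o(1)$ and $\operatorname{Cov}(A_0,A_i)=o(1)$ for $i\ge1$. It also shows that the covariance of $\mathbf A$ converges to that of the non-degenerate vector $\bar{\mathbf A}:=(\sh(f_i))_{1\le i\le r}$.

It follows that the weight $4^je^{\gamma(A_0-Qs)}$ has mean $e^{\gamma^2c_\rho/2}+o(1)$. Under the normalised weight, $((A_0-\gamma s)/\sqrt s,\mathbf A)$ converges in total variation to $(\mathcal N,\bar{\mathbf A})$, where $\mathcal N$ is a standard Gaussian independent of $\bar{\mathbf A}$. Since $\int|\widetilde F(y,\mathbf a)|\,\dd y$ is bounded uniformly in $\mathbf a$, the function $f_L$ is within $o(1)$ in $L^1(\R)$ of
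\[
v\longmapsto e^{\gamma^2c_\rho/2}\int_\R q_L(v+y)\,\E[\widetilde F(y,\bar{\mathbf A})]\,\dd y.
\]
Finally, $\int\E[\widetilde F(y,\bar{\mathbf A})]\,\dd y=I(\phi)$, and $\|q_L(\cdot+y)-q_L\|_{L^1}\to0$ for each $y$ because $s\to\infty$. Dominated convergence gives \eqref{eq:fL}.
\end{proof}

\subsection{Summation over scales}
\begin{proof}[Proof of Lemma \ref{lem:sum}]
We write $\Sigma_L$ as the drift of a process whose terminal value approximates $\mu_h(S)$. Let
\[
\mathfrak s(v):=\int_0^{v_+}2e^{-2\nu u}\,\dd u,\qquad H:=\mathfrak s*q_L,\qquad \mathcal H_k:=\int_SH(V_k)\,\dd m_k.
\]
Then $\frac12H''+\nu H'=q_L$. With $W$ a standard Brownian motion, Dynkin's formula gives
\[
\bE_v[H(Z_1)]-H(v)=\int_0^{\log2}\E[q_L(v+\nu u+W_u)]\,\dd u=:(\log2)\,\widetilde q_L(v),
\]
and $\|\widetilde q_L-q_L\|_{L^1}\to0$ because $s\to\infty$. By the one-step form of the tilt in \eqref{eq:mtopoint},
\[
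\E[\mathcal H_{k+1}\mid\cF_{t_k}]-\mathcal H_k=(\log2)\int_S\widetilde q_L(V_k)\,\dd m_k.
\]
Summing over $k$ and using \eqref{eq:L1small}, we obtain
\begin{equation}\label{eq:doob}
(\log2)\,\Sigma_L=\mathcal H_N-\mathcal H_{k_0}-\sum_{k=k_0}^{N-1}\big(\mathcal H_{k+1}-\E[\mathcal H_{k+1}\mid\cF_{t_k}]\big)+o_\PP(1).
\end{equation}

Since $\mathfrak s(v)\le2v_+\le Ce^{\gamma v/2}$, we have
\begin{equation}\label{eq:Hbound}
0\le H(v)\le e^{\gamma(v-L)/2+O(s)}\qquad\text{uniformly in }v.
\end{equation}
In particular $\E[\mathcal H_{k_0}]\to0$. Next, write $\mathcal H_{k+1}=\int_S\chi(x)\,\dd x$ with $\chi:=4^{k+1}e^{-\gamma V_{k+1}}H(V_{k+1})$. Given $\cF_{t_k}$, the variables $\chi(x)$ and $\chi(y)$ are independent when $|x-y|\ge2^{-k}$. By \eqref{eq:mtopoint} and \eqref{eq:Hbound},
\[
\E\big[\operatorname{Var}(\mathcal H_{k+1}\mid\cF_{t_k})\big]\le C4^{-k}\int_S\E[\chi(x)^2]\,\dd x\le C\sup_ve^{-\gamma v}H(v)^2\le e^{-\gamma L+O(s)}.
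\]
There are at most $N$ martingale increments in \eqref{eq:doob}, so their sum tends to $0$ in $L^2$.

It remains to find the limit of $\mathcal H_N$. If $\nu>0$, then $H\le1/\nu$. Moreover $H(Z_N)\to1/\nu$ in probability, because $Z_N$ is of order $L^3$. Hence $\mathcal H_N-m_N(S)/\nu\to0$ in $L^1$, and \eqref{eq:gmc} gives $\mathcal H_N\to\mu_h(S)/\nu$.

If $\nu=0$, then $|H(v)-2v_+|\le CL$. By \eqref{eq:barrierX}, the negative part of $V_N$ is bounded on $S_0$ by a finite random variable not depending on $N$. Since $\sqrt N\,m_N(S)$ is tight and $L/\sqrt N\to0$,
\[
\mathcal H_N=2\int_SV_N\,\dd m_N+o_\PP(1).
\]
By \eqref{eq:gmc}, this converges to $2\mu_h(S)$.
\end{proof}

\section{The Minkowski content of LQG surfaces}\label{sec:content}

\subsection{A priori bounds on covering numbers and diameters}
Diameters are taken with respect to $D_h$.

\begin{lem}\label{lem:apriori}
There is a constant $C_1$ such that the following hold for all $L\in\R$ and $a\ge0$.
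\begin{itemize}
\item[(i)] $\E\big[\ind_{\cA_a}N_{C_1e^{-\xi L}}(S_0)\big]\le1+C(1+a)e^{\gamma L}$. In particular, $\eps^{d_\gamma}N_\eps(S_0)$ is tight as $\eps\to0$.
\item[(ii)] For every $S\in\cD$,
\[
\PP\big(\diam S>C_1e^{-\xi L}\,\big|\,V(A),\,A\supseteq S\big)\le Ce^{\gamma(L-V(S))}.
\]
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: chaining.} Consider the top, bottom, left and right halves of $T\in\cD$. Apply (M5) to each half, taking for $K_1,K_2$ the middle thirds of its short sides, and for $O$ the open rectangle obtained by lengthening it slightly at both ends. By \eqref{eq:local}, we can cross each half in the long direction so that the four crossings have total $D_h$-length at most
\[
\ell(T):=e^{-\xi V(T)}\,\Xi_T.
\]
Here $\Xi_T$ is a fixed function of $\sh_T$, and its law $\Xi$ has moments of all positive orders.

The union $\Gamma_T\subset T$ of the four crossings is connected. It meets $\Gamma_{T'}$ for each child $T'$, since one of its horizontal crossings contains a left--right crossing of $T'$. Choose $z_T\in\Gamma_T$. If an infinite chain $T_0\supset T_1\supset\cdots$ shrinks to $x$, then by (M1)
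\begin{equation}\label{eq:chain}
D_h(x,z_{T_0})\le\sum_{i\ge0}\ell(T_i).
\end{equation}

\emph{Step 2: marked squares.} Fix a root $S\in\cD$. For integers $J\ge1$, put $I_J:=(L+J-1,L+J]$ and $k_J:=\lceil e^{\xi J/4}\rceil$. Call $T\subset S$ \emph{marked} if one of the following holds.
\begin{itemize}
\item[(a)] $V(T)\le L$.
\item[(b)] $V(T)>L$ and $\Xi_T>e^{\xi(V(T)-L)/2}$.
\item[(c)] $V(T)\in I_J$ for some $J$, and $T$ is the last square of a chain inside $S$ whose heights all exceed $L$ and which has more than $k_J$ heights in $I_J$.
\end{itemize}
A chain without marked squares has all heights above $L$, and at most $k_J$ of them in $I_J$. Each of its squares with height in $I_J$ satisfies $\ell(T)\le e^{-\xi L}e^{-\xi(J-1)/2}$. For such a chain, \eqref{eq:chain} gives
\begin{equation}\label{eq:unmarked}
D_h(x,z_{T_0})\le\tfrac12C_1e^{-\xi L},\qquad\text{where }C_1:=2\sum_{J\ge1}k_Je^{-\xi(J-1)/2}<\infty.
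\end{equation}

To count squares of type (c), let $\pi_J$ be the supremum over $v\in I_J$ of the $\bP_v$-probability of at least $k_J$ returns to $I_J$ before $\tau_L$. By \eqref{eq:green}, the expected number of returns is at most $CJ$. Markov's inequality and the strong Markov property then give $\pi_J\le Ce^{-ck_J/J}$, so that
\begin{equation}\label{eq:pi}
\sum_{J\ge1}Je^{\gamma J}\pi_J<\infty.
\end{equation}
For the walk $Z$, associate to each time of type (c) with $Z\in I_J$ the time of the $k_J$-th preceding visit to $I_J$. This map is injective, and the earlier visit is followed by $k_J$ returns before the walk next goes below $L$. So for any $b$, the expected number of such times before $\tau_b$ is at most $\pi_J$ times the expected number of visits to $I_J$ before $\tau_b$.

\emph{Step 3: proof of (i).} Take $S=S_0$. The indicators of (a) and (b) are characteristics, with norms $1/\gamma$ and
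\[
\int_0^\infty e^{\gamma u}\,\PP(\Xi>e^{\xi u/2})\,\dd u<\infty.
\]
So \eqref{eq:first} applies to them. By Lemma \ref{lem:mto} and \eqref{eq:green2}, the expected number of squares of type (c) on $\cA_a$ is at most $C(1+a)\sum_Je^{\gamma(L+J)}\pi_J$. By \eqref{eq:pi}, the expected number of marked squares on $\cA_a$ is therefore at most $C(1+a)e^{\gamma L}$.

Given $x\in S_0$, take a chain from $S_0$ shrinking to $x$. Apply \eqref{eq:unmarked} to the part that follows its last marked square, or to the whole chain if it has none. This shows that $S_0$ is covered by the balls of radius $C_1e^{-\xi L}$ around the points $z_T$, where $T$ is $S_0$ or a child of a marked square. The first claim of (i) follows, and tightness then follows from \eqref{eq:barrier}.

\emph{Step 4: proof of (ii).} We may assume that $v:=V(S)>L$. If $\diam S>C_1e^{-\xi L}$, then by \eqref{eq:unmarked} some square in $S$ is marked. Hence there is a marked square all of whose strict ancestors in $S$ have height above $L$. By Lemma \ref{lem:mto} and \eqref{eq:green} with $b=L$, the conditional expected numbers of such squares of types (a), (b) and (c) are at most
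\begin{gather*}
e^{\gamma(L-v)},\qquad
\PP\big(\Xi>e^{\xi(v-L)/2}\big)+Ce^{\gamma(L-v)}\int_0^\infty(1+u)e^{\gamma u}\,\PP(\Xi>e^{\xi u/2})\,\dd u,\\
\text{and}\qquad Ce^{\gamma(L-v)}\sum_{J\ge1}Je^{\gamma J}\pi_J,
\end{gather*}
respectively. Each of these is at most $Ce^{\gamma(L-v)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:content}}
For $T\in\cD$ define
\[
T^\eps:=\{x\in T:D_h(x,\partial T)\ge2\eps\},\qquad n_\eps(T):=N_\eps(T^\eps).
\]
Since $D_h$ is a length metric,
\begin{equation}\label{eq:inside}
\text{every open ball of radius $\eps$ that meets $T^\eps$ is contained in $T^\circ$.}
\end{equation}
Such a ball coincides with the corresponding ball of $D_h(\cdot,\cdot\,;B_T)$, and $T^\eps$ is also determined by this internal metric. Thus $n_\eps(T)$ is a function of $\eps^{-1}D_h(\cdot,\cdot\,;B_T)$. It is measurable, because $T^\eps$ is compact and the centres of the balls may be taken rational.

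\begin{lem}\label{lem:squares}
There is $\mathfrak c_\gamma\in(0,\infty)$ such that $\eps^{d_\gamma}n_\eps(S)\to\mathfrak c_\gamma\,\mu_h(S)$ in probability for every $S\in\cD$.
\end{lem}

\begin{proof}
Let $\eps=e^{-\xi L}$. By \eqref{eq:local}, there is a characteristic $\phi$ such that
\[
\phi_L(T)=n_\eps(T)-\sum_{T'\text{ child of }T}n_\eps(T').
\]
For each child $T'$, the set $(T')^\eps$ lies in $T^\eps$. By \eqref{eq:inside}, no ball of radius $\eps$ meets two of these sets. Hence $\phi\ge0$. By (M1), $T^\eps$ is empty for all $T$ of sufficiently high generation, so
\begin{equation}\label{eq:nsum}
n_\eps(S)=\sum_{T\subset S}\phi_L(T).
\end{equation}

We claim that $0<I(\phi)<\infty$. Apply Theorem \ref{thm:lln} to $\phi^K:=\min(\phi,K)\ind_{\{|y|\le K\}}$. By \eqref{eq:nsum},
\[
\eps^{d_\gamma}N_\eps(S_0)\ge e^{-\gamma L}\sum_T\phi^K_L(T)\longrightarrow c_*I(\phi^K)\mu_h(S_0)\qquad\text{in probability.}
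\]
The left-hand side is tight by Lemma \ref{lem:apriori}(i), and $\mu_h(S_0)>0$ almost surely. So $I(\phi^K)$ is bounded in $K$, and $I(\phi)<\infty$ by monotone convergence.

If $I(\phi)=0$, then \eqref{eq:first} and \eqref{eq:nsum} give $n_\eps(S_0)=0$ almost surely for each $\eps$. This is impossible, since the centre of $S_0$ is at positive distance from $\partial S_0$. The lemma now follows from Theorem \ref{thm:lln}, with $\mathfrak c_\gamma:=c_*I(\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:content}]
It suffices to prove \eqref{eq:pathwise}. Choose the subsequence $(\eps_k)$ so that, almost surely, the convergence in Lemma \ref{lem:squares} holds along $(\alpha\eps_k)$ for all $S\in\cD$ and all rational $\alpha>0$.

First consider the reference field $h$ and a set $A$ with $\overline A\subset S_0^\circ$. For small $\eps$ we have $\overline A\subset S_0^\eps$. By \eqref{eq:inside}, for every $n$,
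\[
\sum_{S\in\cD_n,\ S\subset A}n_\eps(S)\ \le\ N_\eps(A)\ \le\ n_\eps(S_0)-\sum_{S\in\cD_n,\ S\cap\overline A=\emptyset}n_\eps(S).
\]
Multiply by $\eps^{d_\gamma}$, take the limit along $(\alpha\eps_k)$, and then let $n\to\infty$. Since $\mu_h$ does not charge dyadic lines, we obtain \eqref{eq:pathwise} for all such $A$, along each sequence $(\alpha\eps_k)$.

Next let $f$ be continuous and possibly random, and write $N^f_\eps$ for the covering numbers of $D_{h+f}$. For $S\in\cD_n$, let $S^-\subset S\subset S^+$ be concentric squares with sides $(1\mp\delta)2^{-n}$. Choose positive rationals such that $\alpha_S^-\le e^{-\xi f}\le\alpha_S^+$ on $S^+$. For either metric, small balls meeting $S^-$ lie in $S^\circ$, and small balls meeting $S$ lie in $S^+$. So (M3) gives, for small $\eps$,
\[
\sum_{S\in\cD_n,\ S\subset A}N_{\alpha_S^+\eps}(S^-)\ \le\ N^f_\eps(A)\ \le\sum_{S\in\cD_n,\ S\cap A\ne\emptyset}N_{\alpha_S^-\eps}(S).
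\]
For large $n$ all these squares lie in $S_0^\circ$, so the previous case applies to every term. Take the limit along $(\eps_k)$. Then let $\delta\to0$ and $n\to\infty$, choosing $\alpha_S^\pm$ ever closer to the extreme values of $e^{-\xi f}$ on $S^+$. Since $\xi d_\gamma=\gamma$, this gives \eqref{eq:pathwise} for $h+f$, with the measure $e^{\gamma f}\mu_h=\mu_{h+f}$.

On an enlarged probability space, any GFF plus a continuous function has the form $h+f$. So does its image under the coordinate change in (M4), which preserves covering numbers and, by \eqref{eq:mucov}, masses. Applying this to countably many rescaled copies of $S_0$ that exhaust $\C$ removes the restriction on $A$.
\end{proof}

\section{Modulus of continuity of the critical metric}\label{sec:modulus}
In this section $\gamma=2$, so that $\nu=0$. We fix $p:=3/2$ and write
\[
\omega_n:=\max_{S\in\cD_n}\diam S,\qquad \cV_n:=\sum_{S\in\cD_n}\mu_h(S)^p.
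\]
The lower bounds in Theorem \ref{thm:modulus} come from the following estimate. It says that the power variation is unlikely to be large when all diameters are small.

\begin{lem}\label{lem:key}
There is an almost surely positive random variable $\zeta$ such that, for all $n\ge1$, $a\ge0$ and $u,w,K>0$,
\[
\PP\big(\cA_a,\ n^{p/2}\cV_n>u,\ n^{\xi/4}\omega_n\le w\big)\le C(1+a)\Big[\frac{K^{1-p}}{u}+K\,\PP\big(\zeta\le wK^{\xi/2}\big)\Big].
\]
\end{lem}

We first deduce the theorem, and prove the lemma afterwards.

\subsection{Proof of Theorem \ref{thm:modulus}, assuming Lemma \ref{lem:key}}
\begin{proof}
By (M1) and (M3), adding a continuous function to the field changes $D_h(z,z')$ by a bounded random factor, uniformly over sufficiently close $z,z'\in\overline U$. So we may work with the reference field. By (M4), we may assume that $U\subset S_0$ for the upper bounds and that $U\supset S_0$ for the lower bounds. In the first case $\omega(2^{-n})\le2\omega_n$, and in the second $\omega(2^{1-n})\ge\omega_n$. It is therefore enough to prove the corresponding statements for $n^{\xi/4}\omega_n$.

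\emph{Upper bounds.} Lemma \ref{lem:apriori}(ii), Lemma \ref{lem:mto} and \eqref{eq:ballot} give
\begin{align*}
\PP\big(\cA_a,\ \omega_n>C_1e^{-\xi L}\big)
&\le Ce^{2L}\,\E\Big[\sum_{S\in\cD_n}e^{-2V(S)}\ind_{\{V(A)>-a\ \forall A\supseteq S\}}\Big]\\
&\le Ce^{2L}\,\bP(\tau_{-a}>n)\le C(1+a)e^{2L}n^{-1/2}.
\end{align*}
Equivalently, for all $w>0$,
\[
\PP\big(\cA_a,\ n^{\xi/4}\omega_n>w\big)\le C(1+a)w^{-2/\xi}.
\]
With \eqref{eq:barrier}, this shows that $n^{\xi/4}\omega_n$ is tight. For $n=2^i$ and $w=i^{(\xi+\eta)/2}$ the bound is summable in $i$. The Borel--Cantelli lemma and the monotonicity of $\omega_n$ give the second assertion of (ii).

\emph{Lower bounds.} Since $g$ is independent of $X$, the convergence in Theorem \ref{thm:wong} is stable with respect to $\cF_\infty:=\sigma(\bigcup_t\cF_t)$. On $S_0$ we have $\mu_h\ge c\,e^{2\min_{S_0}g}M$. Keeping only the largest point of the Poisson process, we find an almost surely positive random variable $\Lambda$ such that, for all $B\in\cF_\infty$ and $u>0$,
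\begin{equation}\label{eq:stable}
\liminf_{n\to\infty}\PP\big(B,\ n^{p/2}\cV_n>u\big)\ge\E\big[\ind_B\big(1-e^{-\Lambda u^{-1/p}}\big)\big].
\end{equation}
Taking $B$ to be the whole space and using \eqref{eq:barrier} and Lemma \ref{lem:key}, we get
\[
\limsup_{n\to\infty}\PP\big(n^{\xi/4}\omega_n\le w\big)\le Ce^{-2a}+\E\big[e^{-\Lambda u^{-1/p}}\big]+C(1+a)\Big[\frac{K^{1-p}}u+K\,\PP\big(\zeta\le wK^{\xi/2}\big)\Big].
\]
This is as small as we wish if we choose $a$ large and $u$ small, then $K$ large, and finally $w$ small. This completes the proof of (i).

Finally, suppose that $\sup_{n\ge1}n^{\xi/4}\omega_n<\infty$ with positive probability. Then for some $a$ and $w$, the event
\[
B:=\cA_a\cap\{n^{\xi/4}\omega_n\le w\text{ for all }n\ge1\}
\]
has positive probability. For $u\ge1$, concavity shows that the right-hand side of \eqref{eq:stable} is at least $c_Bu^{-1/p}$, where $c_B:=\E[\ind_B(1-e^{-\Lambda})]>0$. Apply Lemma \ref{lem:key} with $u=RK^{-p}$, where $K\le1\le R$, and divide by $K$. We obtain
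\[
c_BR^{-1/p}\le C(1+a)\Big[R^{-1}+\PP\big(\zeta\le wK^{\xi/2}\big)\Big].
\]
Letting $K\to0$ gives $c_B\le C(1+a)R^{1/p-1}$, which is false for large $R$. Hence $\limsup_nn^{\xi/4}\omega_n=\infty$ almost surely.
\end{proof}

\subsection{Proof of the key estimate}
\begin{proof}[Proof of Lemma \ref{lem:key}]
Define $L$ by $e^{2L}=K\sqrt n$. Let $\mathcal C$ be the event that some square of generation at least $n$ has height at most $L$. We show that $\cV_n$ is small outside $\mathcal C$, and that $\omega_n$ is large on $\mathcal C$.

\emph{Step 1: outside $\mathcal C$.} Since $\mu_h$ has no atoms, $\cV_k\le\mu_h(S_0)\max_{S\in\cD_k}\mu_h(S)^{p-1}\to0$. So \eqref{eq:telescope} gives
\[
\cV_n=\sum_{k\ge n}\sum_{T\in\cD_k}\Pi(T),\qquad\Pi(T):=\mu_h(T)^p-\sum_{T'\text{ child of }T}\mu_h(T')^p\ge0.
\]
By \eqref{eq:local}, $\Pi(T)=e^{-2pV(T)}\Pi^\circ(\sh_T)$ for a fixed function $\Pi^\circ$.

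We check that $\Pi^\circ(\sh|_\D)$ is integrable. For $b_1\ge b_2\ge b_3\ge b_4\ge0$,
\[
\Big(\sum_ib_i\Big)^p-\sum_ib_i^p\le Cb_1^{p-1}b_2\le C(b_1b_2)^{p/2}.
\]
Lemma \ref{lem:mixed} applies with $q=p/2=3/4$. The variable $\max_{S_0}g$ is independent of $M$ and has all exponential moments. Hence $\E[\Pi(S_0)]<\infty$. Since $V(S_0)$ and $\sh_{S_0}$ are independent, it follows that $\E[\Pi^\circ(\sh|_\D)]<\infty$.

Now apply Lemma \ref{lem:mto}, the Markov property at time $n$, \eqref{eq:green} with $b=L$, and \eqref{eq:ballot}:
\begin{align*}
\E\big[\cV_n\ind_{\cA_a\setminus\mathcal C}\big]
&\le C\,\bP(\tau_{-a}>n)\,\sup_{v>L}\bE_v\Big[\sum_{0\le k<\tau_L}e^{-2(p-1)Z_k}\Big]\\
&\le C(1+a)n^{-1/2}e^{-2(p-1)L}=C(1+a)K^{1-p}n^{-p/2}.
\end{align*}
By Markov's inequality,
\begin{equation}\label{eq:offC}
\PP\big(\cA_a\setminus\mathcal C,\ n^{p/2}\cV_n>u\big)\le C(1+a)K^{1-p}/u.
\end{equation}

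\emph{Step 2: on $\mathcal C$.} By \eqref{eq:local},
\[
\diam T\ge D_h(x_T,\partial T)=e^{-\xi V(T)}\zeta_T,
\]
where $\zeta_T$ is a fixed function of $\sh_T$, and is positive by (M1). Let $\zeta$ have the common law of the $\zeta_T$.

On $\mathcal C$, there is a square $T$ of generation at least $n$ with $V(T)\le L$, all of whose strict ancestors of generation at least $n$ have height above $L$. For this square,
\[
\omega_n\ge\diam T\ge e^{-\xi L}\zeta_T=K^{-\xi/2}n^{-\xi/4}\zeta_T.
\]
If $n^{\xi/4}\omega_n\le w$, it follows that $\zeta_T\le wK^{\xi/2}$. We count such squares with Lemma \ref{lem:mto}. Each trajectory of $Z$ contributes at most once, with weight at most $e^{2L}$, and $\sh$ is independent of $Z$. Therefore
\[
\PP\big(\cA_a\cap\mathcal C,\ n^{\xi/4}\omega_n\le w\big)\le Ce^{2L}\,\bP(\tau_{-a}>n)\,\PP\big(\zeta\le wK^{\xi/2}\big)\le C(1+a)K\,\PP\big(\zeta\le wK^{\xi/2}\big).
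\]
Adding this to \eqref{eq:offC} completes the proof.
\end{proof}

\end{document}
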